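\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hk}{\mathcal{H}^k}
\newcommand{\set}{\mathcal{S}}
\newcommand{\NL}{\mathcal{N}_L}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\nor}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title{Aggregation on minimal varifolds and a critical mass in the higher-dimensional parabolic-parabolic Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We investigate global solutions of the Neumann problem for
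\[ u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+u \]
in an arbitrary smooth bounded domain $\Omega\subset\R^n$, $n\ge3$. No symmetry, smallness or lower energy bound is assumed. Outside a set of times of finite measure, every global solution is shown to accumulate only at steady states or at aggregates on stationary rectifiable varifolds of codimension two. These aggregates carry at least the mass $8\pi$ per unit volume in $\Omega$, and $4\pi$ on $\pO$. Consequently, there is a geometric threshold $m_\star(\Omega)>0$ below which no mass aggregates in infinite time. For a ball we compute this threshold; in three dimensions it is $16\pi$ times the radius.
\end{abstract}

\section{Introduction}
This paper is concerned with the chemotaxis model of Keller and Segel (\cite{KS}),
\begin{equation}\label{0}
\left\{\begin{array}{ll}
u_t=\Delta u-\nabla\cdot(u\nabla v), & x\in\Omega,\ t>0,\\[1mm]
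v_t=\Delta v-v+u, & x\in\Omega,\ t>0,\\[1mm]
\partial_\nor u=\partial_\nor v=0, & x\in\pO,\ t>0,\\[1mm]
u(x,0)=u_0(x),\quad v(x,0)=v_0(x), & x\in\Omega,
\end{array}\right.
\end{equation}
for a cell density $u$ and a signal concentration $v$. Throughout, $\Omega\subset\R^n$ is a smooth bounded domain with outer normal $\nor$, $n\ge3$, and $u_0\in C^0(\bar\Omega)$ and $v_0\in W^{1,\infty}(\Omega)$ are positive in $\bar\Omega$. The mass $m=\io u_0$ is conserved, and
\begin{equation}\label{energy}
\frac{d}{dt}\F(u,v)=-\D(u,v),
\end{equation}
where
\begin{align*}
\F(u,v)&:=\frac12\io|\nabla v|^2+\frac12\io v^2-\io uv+\io u\ln u,\\
\D(u,v)&:=\io(\Delta v-v+u)^2+\io\frac{|\nabla u-u\nabla v|^2}{u}.
\end{align*}
We also write $\E(v):=\io|\nabla v|^2$ and $k:=n-2$.

\medskip\noindent
{\bf The problem of aggregation in infinite time.}\quad
Bounded solutions of (\ref{0}) converge to equilibria (\cite{FLP}). In planar domains all solutions of mass below $4\pi$ are bounded (\cite{NSY}), while unbounded ones exist for suitable larger masses (\cite{HWa}). For the planar parabolic-elliptic simplification, aggregates formed in infinite time are point masses of size $8\pi$ in the interior and $4\pi$ on the boundary (\cite{SS}). We refer to \cite{CS} for recent results on the typical behavior in that setting.

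For $n\ge3$, Winkler found unbounded radial solutions of every mass (\cite{W10}). He later proved that radial solutions of very negative energy cease to exist in finite time (\cite{W13}), by bounding $-\F$ through a sublinear power of $\D$. Further blow-up criteria can be found in \cite{Mi} and \cite{LZ}. The argument of \cite{W13} relies on the fact that a radial solution can concentrate only at the origin.

Without symmetry, much larger singular sets have to be taken into account. Indeed, in certain domains of revolution Agudelo and Pistoia constructed steady states which concentrate along $k$-dimensional minimal submanifolds of $\pO$ (\cite{AP}). It is thus natural to ask which aggregates can be formed by a solution that escapes finite-time blow-up. The existing blow-up analysis for the higher-dimensional Liouville equation (\cite{DH}, \cite{FWWW}) deals with exact stationary solutions. By contrast, the energy of a global solution of (\ref{0}) might tend to $-\infty$, and then $\D$ need not even be bounded along any sequence of times.

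\medskip\noindent
{\bf Main results.}\quad
By a {\em stationary varifold} we mean a pair $(\Gamma,\vartheta)$, where $\Gamma\subset\bar\Omega$ is a countably $k$-rectifiable Borel set and $\vartheta>0$, such that $0<\int_\Gamma\vartheta\,d\Hk<\infty$ and
\[
\int_\Gamma\vartheta\,\dv_\Gamma X\,d\Hk=0\qquad\mbox{for all $X\in C^1(\bar\Omega;\R^n)$ with $X\cdot\nor=0$ on $\pO$.}
\]
When $n=3$, one may think of a network of line segments and boundary geodesics whose tensions $\vartheta$ are in equilibrium. Our first result applies to every global solution.

\begin{theo}\label{T1}
Let $(u,v)$ be a global solution of (\ref{0}). Then there is a set $\mathcal T\subset(0,\infty)$ of finite measure such that every sequence $t_j\to\infty$ outside $\mathcal T$ has a subsequence along which $(u_j,v_j):=(u,v)(\cdot,t_j)$ has one of the following properties.

(i) $u_j\to u_\infty$ in $L^1(\Omega)$ and $v_j\rightharpoonup v_\infty$ in $W^{1,2}(\Omega)$, where $u_\infty=me^{v_\infty}/\io e^{v_\infty}$ and $v_\infty$ is a weak solution of the Neumann problem for $-\Delta v_\infty+v_\infty=u_\infty$.

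(ii) $\E(v_j)\to\infty$, and there are a stationary varifold $(\Gamma,\vartheta)$ and a measure $\mu$ such that, as measures on $\bar\Omega$,
\begin{equation}\label{agg}
\frac{|\nabla v_j|^2}{\E(v_j)}\,dx\rightharpoonup\vartheta\,\Hk|_\Gamma,\qquad
u_j\,dx\rightharpoonup\mu\ge8\pi\,\Hk|_{\Gamma\cap\Omega}+4\pi\,\Hk|_{\Gamma\cap\pO}.
\end{equation}
If $\F$ is bounded along the solution, then in case (ii) also $u_j\to0$ in measure.
\end{theo}

The second alternative requires a mass of at least
\[
m_\star(\Omega):=\inf\Big\{8\pi\Hk(\Gamma\cap\Omega)+4\pi\Hk(\Gamma\cap\pO)\ \Big|\ (\Gamma,\vartheta)\mbox{ is a stationary varifold}\Big\}.
\]
This number is positive, because the monotonicity formula of \cite{GJ} gives $\vartheta\le C(\Omega)\int_\Gamma\vartheta\,d\Hk$ almost everywhere. Hence, although there is no mass threshold for blow-up when $n\ge3$, there is one for aggregation in infinite time.

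\begin{theo}\label{T2}
Let $0<m<m_\star(\Omega)$.

(a) Along every global solution of mass $m$ the energy is bounded. Moreover, every weak limit of $u(\cdot,t)dx$ as $t\to\infty$ has a density $u_\infty\in L^1(\Omega)$ as in Theorem \ref{T1} (i).

(b) For each $M>0$ there are $K_0>0$ and $T>0$ such that whenever $\io u_0=m$, $\io v_0\le M$ and $\F(u_0,v_0)\le-K_0$, the solution blows up no later than at time $T$.
\end{theo}

Part (b), a by-product of our analysis, is the criterion of \cite{W13} without symmetry in this range of masses. In the geometry considered there, the threshold is explicit. Let $\alpha_k$ denote the volume of the unit ball in $\R^k$.

\begin{theo}\label{T3}
We have $m_\star(B_R)=8\pi\alpha_kR^k$; in particular $m_\star(B_R)=16\pi R$ if $n=3$. For each $m\ge m_\star(B_R)$ there are smooth positive pairs $(u_j,v_j)$ with $\partial_\nor v_j=0$ and $\io u_j=m$ such that $\io v_j$, $\F(u_j,v_j)$ and $\D(u_j,v_j)$ are bounded, but $\E(v_j)\to\infty$.
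\end{theo}

The second statement shows that in a ball the threshold is optimal for the estimate (\ref{coer}) on which Theorem \ref{T2} rests. We do not construct a time-dependent solution which realizes alternative (ii). Nor do we claim that the steady states in (i) are bounded, or that $\mu$ is carried by $\Gamma$ alone.

\medskip\noindent
{\bf Plan of the paper.}\quad
Following the strategy of \cite{W13}, we compare energy and dissipation. Theorem \ref{T51} will assert that, for every mass,
\[
\F(u,v)\ge-C\big(\D(u,v)+\E(v)+1\big)^\theta\qquad\mbox{with some }\theta<1.
\]
On a thin filament of line density $8\pi$ the leading terms in $\F$ cancel exactly, so this inequality depends on a sharp constant. Section \ref{s3} expresses $v$ as a sum of mass ratios over all scales. Section \ref{s4} shows that at most points and scales these ratios hardly exceed $8\pi$. Concentrating sequences are analyzed in Section \ref{s5}, and the theorems are proved in Sections \ref{s6} and \ref{s7}.

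Several tools are borrowed. The monotonicity formula is a version of the one known for the Liouville equation (cf.\ \cite{DH}), combined with a reflection as in \cite{GJ}. The harmonic approximation in Section \ref{s4} goes back to \cite{All}, and the symmetrization of the Newtonian kernel is customary in chemotaxis (cf.\ \cite{SS}). The passage from stress tensors to varifolds is modelled on Ginzburg-Landau theory (\cite{AS}). The field (\ref{green}) adapts those of \cite{Br} and \cite{Vo}.

\section{Preliminaries}
The following facts are standard (\cite{HWi}, \cite{NSY}, \cite{W10}).

\begin{lem}\label{L21}
Problem (\ref{0}) has a unique positive classical solution on a maximal interval $[0,T_{max})$. It is continuous in time with values in $C^0(\bar\Omega)\times W^{1,n+1}(\Omega)$, and $\|u(\cdot,t)\|_{L^\infty}\to\infty$ as $t\nearrow T_{max}$ if $T_{max}<\infty$. It satisfies (\ref{energy}), $\io u=m$ and $\io v\le\max\{m,\io v_0\}$.
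\end{lem}

Accordingly, we fix $m,M>0$ and work in the class
\[
\set:=\Big\{(u,v)\in C^1(\bar\Omega)\times C^2(\bar\Omega)\ \Big|\ u,v>0,\ \partial_\nor v=0,\ \io u=m,\ \io v\le M\Big\}.
\]
Constants, including those implied by $\lesssim$ and $O(\cdot)$, may depend on $n,\Omega,m,M$. For $(u,v)\in\set$ let
\[
f:=\Delta v+u,\qquad q:=f^2+\frac{|\nabla u-u\nabla v|^2}{u},\qquad Q:=1+\D+\E,
\]
and introduce the stress tensor $S:=\frac12|\nabla v|^2I-\nabla v\otimes\nabla v$. The Gagliardo-Nirenberg inequality gives $\io v^2\lesssim1+\E^{n/(n+2)}$, so that
\begin{equation}\label{q}
\io q\lesssim1+\D+\E^{\frac n{n+2}}.
\end{equation}
Testing $-\Delta v=u-f$ by $v$, we therefore obtain
\begin{equation}\label{F}
\io uv=\E+O\big(Q^{\frac{n+1}{n+2}}\big),\qquad
\F=\io u\ln u-\frac12\io uv+O\big(Q^{\frac{n+1}{n+2}}\big).
\end{equation}
Since $\dv S=(u-f)\nabla v$, every $C^1$ field $X$ tangent to $\pO$ satisfies
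\begin{equation}\label{tan}
\io S:DX=\io u\dv X+\io(\nabla u-u\nabla v+f\nabla v)\cdot X.
\end{equation}

To treat interior and boundary points together, we extend these functions to a thin neighborhood $\Omega'$ of $\bar\Omega$. Let $x^*:=x$ in $\bar\Omega$, and let $x^*$ be the mirror image of $x$ with respect to $\pO$ otherwise. Put $J:=|\det Dx^*|$ and $\mathsf B:=J(Dx^*)^{-1}(Dx^*)^{-T}$. Both are Lipschitz, and they equal $1$ and $I$ in $\bar\Omega$. We extend $v,q,u,f$ as $v(x^*)$, $q(x^*)$, $Ju(x^*)$, $Jf(x^*)$. By the Neumann condition, $v\in W^{2,\infty}(\Omega')$ and
\begin{equation}\label{eq}
-\dv(\mathsf B\nabla v)=u-f\qquad\mbox{in }\Omega'.
\end{equation}
For sets $E\subset\Omega'$ we write $u(E):=\int_Eu$ and $\nu(E):=\int_E|\nabla v|^2$.

\begin{lem}\label{L22}
Let $B=B_r(x)\subset\Omega'$, let $X$ be Lipschitz with support in $\bar B$, and put $Y:=u(B)+\nu(B)$. Then
\[
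\Big|\int S:DX-\int u\dv X\Big|\lesssim\|DX\|_\infty\Big\{r\Big(Y\int_Bq\Big)^{\frac12}+\big(r+\dist(x,\Omega)\big)Y\Big\}.
\]
\end{lem}
\begin{proof}
Multiply (\ref{eq}) by $X\cdot\nabla v$, use $|u\nabla v-J\nabla(u/J)|\lesssim(uq)^{1/2}$, and integrate by parts. The terms containing $q$ or $f$ are estimated by the Cauchy-Schwarz inequality. Each remaining error contains a factor $\mathsf B-I=O(r+\dist(x,\Omega))$, or a factor $X=O(r\|DX\|_\infty)$ multiplied by $\nabla\mathsf B$ or $\nabla J$.
\end{proof}

\section{A monotonicity formula and a representation of $v$}\label{s3}
In this and the next section, $(u,v)\in\set$ and the numbers $A,\eps$ are supposed to satisfy
\begin{equation}\label{A}
A\ge A_0,\qquad\E\le A,\qquad\int_{\Omega'}q\le\eps A,\qquad0<\eps\le\eps_0,
\end{equation}
where $A_0$ is a large and $\eps_0$ a small constant.

Let $\psi(x):=c\exp(-1/(1-|x|^2))$ in $B_1$ and $\psi:=0$ elsewhere. We choose $c$ so that $\chi:=\psi^2$ has integral $1$ over each $k$-plane through the origin. Define $\eta\ge0$ by $\nabla\chi=-2\pi\eta x$. Polar coordinates and the identity $k|\mathbb S^{n-1}|=2\pi|\mathbb S^{k-1}|$ show that $\int_{\R^n}\eta=1$. With $\chi_r:=r^{-k}\chi(\cdot/r)$ and $\eta_r:=r^{-n}\eta(\cdot/r)$, put
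\begin{gather*}
U_r(x):=\chi_r*u(x),\qquad T_r(x):=\chi_r*|\nabla v|^2(x),\qquad V_r(x):=\eta_r*v(x),\\
b_r(x):=-r\partial_rV_r(x)=-\int\eta_r(x'-x)\,(x'-x)\cdot\nabla v(x')\,dx',\\
Z_r(x):=\int\eta_r(x'-x)\big((x'-x)\cdot\nabla v(x')\big)^2dx'.
\end{gather*}
Then $b_r^2\le Z_r\lesssim T_{2r}$. For a $k$-plane through $x$ with density $8\pi$ one would have $U_r=8\pi$ and $b_r=4$.

Let $r_1>0$ be a small constant, to be fixed in the next proof, and write $\ell_r:=\ln\frac1r$. For $0<\sigma\le r_1$, call $x$ {\em $\sigma$-admissible} if
\[
\dist(x,\Omega)\le\sigma^{\frac12}\qquad\mbox{and}\qquad\int_{B_r(x)\cap\Omega'}q\le11^nAr^{n-\frac72}\quad\mbox{for all }r\in[\sigma,1].
\]

\begin{lem}\label{L31}
If $x$ is $\sigma$-admissible and $\sigma\le s\le r\le r_1$, then at $x$ we have
\begin{gather}
s^{-k}\nu(B_s(x))+\big(s^{-k}u(B_s(x))\big)^2+b_s^2\lesssim A+\ell_s,\qquad|U_s-2\pi b_s|\lesssim s^{\frac15}A^{\frac12},\label{morrey}\\
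T_s+4\pi\int_s^r(Z_\rho-2b_\rho)\frac{d\rho}\rho\le T_r+Cr^{\frac15}A+C(A+\ell_s)^{\frac12}.\label{mono}
\end{gather}
Moreover, every Lipschitz field $X$ supported in $\bar B_r(x)$ satisfies
\begin{equation}\label{stress}
\Big|\int S:DX-\int u\dv X\Big|\lesssim r^{k+\frac15}A\|DX\|_\infty.
\end{equation}
\end{lem}
\begin{proof}
Take $x$ as the origin. Testing (\ref{eq}) by $\chi_r$ gives
\[
|U_r-2\pi b_r|\lesssim r^{\frac14}(A+T_{2r})^{\frac12},\qquad\mbox{and hence}\qquad U_r\lesssim(A+T_{2r})^{\frac12}.
\]
For $X(x'):=\chi_r(x')x'$ we compute
\[
S:DX=-\tfrac12(r\partial_r\chi_r)|\nabla v|^2+2\pi\eta_r(x'\cdot\nabla v)^2,\qquad\dv X=2\chi_r-r\partial_r\chi_r.
\]
Lemma \ref{L22} thus yields
\begin{equation}\label{ode}
r\partial_r(T_r-2U_r)=4\pi(Z_r-2b_r)+O\big(r^{\frac14}(A+T_{2r}+T_{4r})\big),
\end{equation}
with a constant independent of $r_1$. Now $Z_r-2b_r\ge-1$, and $T_r\le C(r_1)A$ for $r\in[r_1,4r_1]$. Therefore $Y:=\sup_{s\le r\le4r_1}T_r$ satisfies
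\[
Y\le C(r_1)A+C(A+Y)^{\frac12}+4\pi\ell_s+Cr_1^{\frac14}Y.
\]
Fixing $r_1$ small, we conclude that $Y\lesssim A+\ell_s$, which gives (\ref{morrey}). Then (\ref{mono}) follows by integrating (\ref{ode}), and (\ref{stress}) follows from Lemma \ref{L22}.
\end{proof}

This proof works for any smooth, radial, nonincreasing kernel $\chi$ which is supported in $\bar B_1$, positive on $\bar B_{1/2}$ and normalized as above. We shall use this remark in Section \ref{s5}.

Next we discard the points near which $q$ is too concentrated. Let
\[
G:=\Big\{x\in\Omega\ \Big|\ \int_{B_r(x)\cap\Omega'}q\le Ar^{n-3}\mbox{ for all }r>0\Big\}.
\]
Points of $G$ are $\sigma$-admissible for every $\sigma$.

\begin{lem}\label{L32}
We have $\int_{\Omega\setminus G}uv\lesssim\eps^{1+\frac1{2n}}A$.
\end{lem}
\begin{proof}
If $n=3$ then $G=\Omega$. Otherwise, for $x\in\Omega\setminus G$ let $r=r(x)$ be the supremum of the radii for which the defining inequality fails. Then $r\le\eps^{1/n}$, $\int_{B_r(x)}q=Ar^{n-3}$, and $x$ is $r$-admissible. Let $\zeta$ be a standard cut-off function supported in $B_{10r}(x)$ and equal to $1$ on $B_{5r}(x)$. Testing (\ref{eq}) by $\zeta(v-V_{10r}(x))$ and using Poincar\'e's inequality and (\ref{morrey}), we find
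\[
\int\zeta u\,(v-V_{10r}(x))\lesssim r^k(A+\ell_r).
\]
Since $V_{r_1}\lesssim1$, (\ref{morrey}) also gives $V_{10r}(x)\lesssim(A+\ell_r)^{1/2}\ell_r$ and $\int\zeta u\lesssim r^k(A+\ell_r)^{1/2}$. Hence
\[
\int_{B_{5r}(x)}uv\lesssim r^kA\ell_r^2\lesssim r^{\frac12}\int_{B_r(x)}q.
\]
Vitali's covering lemma completes the proof.
\end{proof}

Let $u^*$ be the Hardy-Littlewood maximal function of $u1_{\Omega'}$, and set
\[
N(x):=\tfrac12\ln\big(u^*(x)+r_1^{-2}\big),\qquad\lambda(x):=e^{-N(x)}.
\]
Jensen's inequality and the classical estimate $\io u^*\lesssim1+\io u\ln(e+u)$ imply
\begin{equation}\label{ent}
2\io uN\le\io u\ln u+C\ln\Big(2+\Big(\io u\ln u\Big)_+\Big).
\end{equation}

\begin{lem}\label{L33}
For $x\in G$ and $0<r\le r_1$,
\begin{equation}\label{rep}
v(x)=\int_{\min\{\lambda(x),r\}}^rb_\rho(x)\frac{d\rho}\rho+O\big(A^{\frac12}\ell_r^{\frac32}\big).
\end{equation}
Furthermore, there is $C_0\ge1$ such that $v(x)\le4N(x)$ whenever $x\in G$ and $N(x)\ge C_0A$.
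\end{lem}
\begin{proof}
We have $v(x)=V_r(x)+\int_0^rb_\rho\,d\rho/\rho$, and $V_r(x)\lesssim A^{1/2}\ell_r^{3/2}$ by (\ref{morrey}). Since $U_\rho\lesssim\rho^2u^*(x)$, (\ref{morrey}) also shows that $\int_0^{\lambda}|b_\rho|\,d\rho/\rho\lesssim A^{1/2}$. This proves (\ref{rep}). Inserting $Z_\rho-2b_\rho\ge2b_\rho-4$ into (\ref{mono}) with $s=\lambda$ and $r=r_1$, we obtain $v\le2N+CA+CN^{1/2}$. The last assertion follows.
\end{proof}

\section{A sharp estimate for $\io uv$ in terms of the entropy}\label{s4}
The core of the paper is the following statement, in which the factor $4$ is essential.

\begin{lem}\label{L41}
There is $\gamma=\gamma(n)\in(0,1)$ such that (\ref{A}) implies $\int_Gu\,(v-4N)_+\lesssim A^{1-\gamma}$.
\end{lem}

We prepare its proof by selecting good points and scales. With a large $K=K(n)$, to be fixed in Lemma \ref{L43}, let
\[
\Xi:=A^{\frac1{4n}},\qquad\Lambda:=\Xi^{\frac1K},\qquad L_0:=A^{-20},\qquad\mathcal I:=[e^{-C_0A},L_0].
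\]
We write $a\preceq b$ if $a\lesssim\Lambda^pb$ with an exponent $p$ that depends on $n$ but not on $K$. To each $L\in\mathcal I$ we attach the two smaller scales
\[
s:=L/\Xi,\qquad d:=L/\Xi^2.
\]
At $d$-admissible points and for $d\le r\le400L$, the right-hand side of (\ref{stress}) is $O(A^{-3}r^k\|DX\|_\infty)$, and $\nu(B_r(x))\lesssim Ar^k$. These statements, like the quantities $U,T,Z,b$, are invariant under the rescaling $(u,v)\mapsto(a^2u(a\,\cdot),v(a\,\cdot))$.

If $x_0\in G$, then every $x\in B_{10L}(x_0)$ is $d$-admissible. Indeed, $10L\le d^{1/2}$, and for $r\in[d,1]$ we have
\[
\int_{B_r(x)\cap\Omega'}q\le A\big(11\max\{r,L\}\big)^{n-3}\le11^nAr^{n-\frac72}.
\]

Call $x$ {\em calm} (for $L$) if it is $d$-admissible and $Z_r(x)\le\Lambda$ for all $r\in[d,400L]$. Let $\NL$ be the set of $d$-admissible points that are not calm. Since $Z\le2(Z-2b)+4$, (\ref{mono}) shows that
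\begin{equation}\label{Zint}
\int_\sigma^{r_1}Z_\rho(x)\frac{d\rho}\rho\lesssim A\qquad\mbox{if $x$ is $\sigma$-admissible and $\sigma\ge e^{-2C_0A}$.}
\end{equation}
As $Z_r\lesssim Z_\rho$ for $\rho\in[2r,3r]$, each $x\in\NL$ satisfies $\int_d^{1200L}Z_\rho\,d\rho/\rho\gtrsim\Lambda$. Thus, by Fubini's theorem,
\begin{equation}\label{rare}
\int_{\mathcal I}\Big(u(\NL)+\frac{\nu(\NL)}A\Big)\frac{dL}L\lesssim\frac{A\ln A}\Lambda.
\end{equation}
At a calm point, (\ref{morrey}) and $b^2\le Z$ give $u(B_r(x))\lesssim\Lambda^{1/2}r^k$ for $d\le r\le200L$. A ball of radius $r$ containing a calm point lies in the ball of radius $2r$ about that point. Hence every measure $\beta\ge0$ satisfies
\begin{equation}\label{fub}
\int_{\{x\ {\rm calm}\}}u(x)\,r^{-k}\beta(B_r(x))\,dx\lesssim\Lambda^{\frac12}\beta(\R^n)\qquad\mbox{for }d\le r\le100L.
\end{equation}

Finally, let $\Pi$ be any $k$-plane through a calm point $x$, and denote by $\nabla_\Pi$ the gradient in the directions of $\Pi$. We claim that for $d\le r\le200L$,
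\begin{equation}\label{height}
r^{-n}\int_{B_{r/2}(x)}\dist^2(\cdot,\Pi)\,d\nu\lesssim r^{-k}\int_{B_r(x)}|\nabla_\Pi v|^2+\Lambda.
\end{equation}
To see this, use coordinates $x'=(y,z)\in\R^2\times\R^k$ with $x=0$ and $\Pi=\{y=0\}$. For $X:=\chi_r\cdot(y,0)$ we have
\[
S:DX=\chi_r|\nabla_zv|^2-\pi\eta_r|y|^2|\nabla v|^2+2\pi\eta_r(x'\cdot\nabla v)(y\cdot\nabla_yv),
\]
and $\int S:DX=O(\Lambda^{1/2})$ by (\ref{stress}). Young's inequality and $Z_r\le\Lambda$ now give (\ref{height}).

At scale $L$, (\ref{height}) only suggests a relative thickness of order $A^{-1/2}$. The next lemma gains the factor $\Xi^{-1}$ by passing to the scale $s$.

\begin{lem}\label{L42}
Let $x_0\in G$ be calm, and suppose that
\[
T_L(x_0)\ge A\Lambda^{-\frac18}\qquad\mbox{and}\qquad\nu(B_L(x_0)\cap\NL)\le\tfrac12\nu(B_L(x_0)).
\]
Then there is a set $\CC\subset B_{2L}(x_0)$ of calm points with
\begin{equation}\label{core}
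u(B_{2L}(x_0)\setminus\CC)\le u(B_{2L}(x_0)\cap\NL)+C\Lambda^{-1}L^k,
\end{equation}
such that each $x\in\CC\cap B_L(x_0)$ lies on a $k$-plane $\Pi$ satisfying
\begin{equation}\label{flat}
s^{-k}\int_{B_{16s}(x)}|\nabla_\Pi v|^2\preceq1,\qquad\sup_{x'\in\CC\cap B_s(x)}\dist(x',\Pi)\preceq s\,\Xi^{-1}A^{-\frac12}.
\end{equation}
\end{lem}
\begin{proof}
Rescale so that $x_0=0$ and $L=1$.

{\em Step 1: Approximately invariant directions.} The calm points of $B_1$ have $\nu$-measure $\gtrsim A\Lambda^{-1/8}$. On the other hand, the $\Lambda^{-1/4}$-neighborhood of an affine subspace of dimension less than $k$ meets $B_1$ in a set of $\nu$-measure $\lesssim A\Lambda^{-1/4}$. This follows by covering it with balls of radius comparable to $\Lambda^{-1/4}$.

We can therefore choose calm points $p_0,\dots,p_k\in B_1$, each at distance at least $\Lambda^{-1/4}$ from the affine hull of the preceding ones. Since $Z_{400}(p_i)\le\Lambda$, subtraction gives $\int_{B_{100}}((p_i-p_0)\cdot\nabla v)^2\lesssim\Lambda$. Choose orthogonal coordinates $(y,z)\in\R^2\times\R^k$ such that the vectors $p_i-p_0$ span the $z$-space. Then
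\[
\int_{B_{100}}|\nabla_zv|^2\preceq1.
\]
By (\ref{height}) with $r=90$, every calm $x=(y,z)\in B_2$ satisfies
\begin{equation}\label{h1}
\int_{B_{12}(x)}|y'-y|^2\,d\nu(y',z')\preceq1.
\end{equation}
By (\ref{fub}) and Chebyshev's inequality, there is a set $\CC\subset B_2$ of calm points which obeys (\ref{core}) and on which
\begin{equation}\label{tilt}
r^{-k}\int_{B_r(x)}|\nabla_zv|^2\preceq1\qquad\mbox{for }r\in\{16d,16s\}.
\end{equation}

{\em Step 2: A smooth graph.} Fix a smooth radial probability density $\kappa$ on $\R^k$, supported in $|z|\le5$ and positive for $|z|\le4$. Fix also a smooth cut-off function $\varphi$ on $\R^2$, supported in $|y|\le5$ and equal to $1$ for $|y|\le4$. For $|z|\le2$ define
\[
g(z):=\int\kappa(z'-z)\varphi(y')\,d\nu,\qquad H(z):=\frac1{g(z)}\int\kappa(z'-z)\varphi(y')\,y'\,d\nu.
\]
Here $g\gtrsim A\Lambda^{-1/8}$ and $\|g\|_{C^2}\lesssim A$. Subtract the $y$-coordinate of $p_0$ from $H$ and apply (\ref{h1}) and the Cauchy-Schwarz inequality. This gives
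\begin{equation}\label{H}
|DH|+|D^2H|\preceq A^{-\frac12}.
\end{equation}

{\em Step 3: The set $\CC$ lies close to this graph.} Let $x=(y,z)\in\CC$ and $\kappa_d:=d^{-k}\kappa(\cdot/d)$. As $\kappa_d$ and $\kappa$ are radial and have the same integral, $\kappa_d-\kappa=\Delta\zeta$ for a radial $\zeta$ supported in $|z|\le5$ with $\|\zeta\|_{C^2}\lesssim d^{-k}$. For $i=1,2$ consider
\[
X(y',z'):=\varphi(y')\big(\zeta(z'-z)e_i,\ -(y'-y)_i\nabla\zeta(z'-z)\big).
\]
The mixed derivatives cancel in the symmetric part of $DX$. Thus, up to terms containing $\nabla\varphi$,
\[
S:DX=-\varphi\,(y'-y)_i\Big(\tfrac12|\nabla v|^2\Delta\zeta-D^2\zeta(\nabla_zv,\nabla_zv)\Big).
\]
On the support of $\nabla\varphi$ we have $|y'-y|\ge2$, so the omitted terms are controlled by (\ref{h1}). Using (\ref{stress}) and Step 1, we conclude that
\[
\Big|\int\varphi(y')\,(\kappa_d-\kappa)(z'-z)\,(y'-y)\,d\nu\Big|\preceq d^{-k}.
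\]
Consider the part of this integral that contains $\kappa_d$. By (\ref{h1}), the region $|y'-y|>5d$ contributes $\preceq d^{-k-1}$. The remaining region lies in $B_{8d}(x)$. By (\ref{height}) and (\ref{tilt}), it contributes at most
\[
Cd^{-k}\,\nu(B_{8d}(x))^{\frac12}\Big(\int_{B_{8d}(x)}|y'-y|^2d\nu\Big)^{\frac12}\preceq dA^{\frac12}.
\]
Since $d^{-k-2}=\Xi^{2n}=A^{1/2}$, we arrive at $g(z)|H(z)-y|\preceq dA^{1/2}$. Therefore
\[
|H(z)-y|\preceq dA^{-\frac12}\qquad\mbox{for all }(y,z)\in\CC.
\]

For $x=(y,z)\in\CC\cap B_1$, let $\Pi$ be the plane through $x$ with slope $DH(z)$. By (\ref{H}), the points of $\CC\cap B_s(x)$ have distance $\preceq(d+s^2)A^{-1/2}=2s\Xi^{-1}A^{-1/2}$ from $\Pi$. Moreover $|\nabla_\Pi v|\le|\nabla_zv|+|DH(z)||\nabla v|$. Hence (\ref{tilt}) and (\ref{H}) give the first inequality in (\ref{flat}).
\end{proof}

With this degree of flatness, a Pohozaev argument detects the planar constant $8\pi$.

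\begin{lem}\label{L43}
If $K=K(n)$ is sufficiently large, then in the situation of Lemma \ref{L42} every $x\in\CC\cap B_L(x_0)$ with $u(B_s(x)\setminus\CC)\le\Lambda^{-1/8}s^k$ satisfies
\[
U_s(x)\le8\pi+C_1\Lambda^{-\frac18}
\]
with a constant $C_1$.
\end{lem}
\begin{proof}
Rescale and rotate so that $x=0$, $s=1$ and $\Pi=\{y=0\}$. Then $|y|\le w$ on $\CC\cap B_1$, where $0<w\preceq\Xi^{-1}A^{-1/2}$.

{\em Step 1: Reduction to a Newtonian potential.} By (\ref{height}) and (\ref{flat}), $\int_{B_8}|y|^2|\nabla v|^2\preceq1$. Apply Poincar\'e's inequality in $\{1<|y|<4,\ |z|<4\}$, and then, after a cut-off in $y$, the planar Hardy inequality $\int h^2dy\le\int|y|^2|\nabla_yh|^2dy$. We obtain a constant $c$ with $\|v-c\|_{L^2(B_3)}\preceq1$.

Let $\zeta\in C_0^\infty(B_3)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $B_2$, and put $\rho:=\zeta u$. By (\ref{eq}), $\zeta(v-c)=W+h_1+h_2$, where the three terms are the Newtonian potentials of
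\[
\rho,\qquad(v-c)\Delta\zeta-2\dv((v-c)\nabla\zeta),\qquad\zeta\dv((\mathsf B-I)\nabla v)-\zeta f,
\]
respectively. Here $\|\nabla h_1\|_{L^2(\R^n)}\preceq1$, and $h_1$ is harmonic in $B_2$. By admissibility, $\|\nabla h_2\|_{L^2(\R^n)}\lesssim L^{1/4}A^{1/2}$. Consequently,
\begin{equation}\label{W}
\int_{\R^n}|\nabla W|^2\preceq A,\qquad\int_{\R^n}|\nabla_zW|^2\preceq1,\qquad\sup_{B_1}|\nabla h_1|\preceq1.
\end{equation}

{\em Step 2: Symmetrization.} Let $\omega:=|\mathbb S^{n-1}|$. If $g\ge0$ is bounded and compactly supported with Newtonian potential $W_g$, then for Lipschitz fields $X$,
\begin{equation}\label{sym}
-\int gX\cdot\nabla W_g=\frac1{2\omega}\iint\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^n}\,g(x)g(x')\,dx\,dx'.
\end{equation}
For $X=(y,0)$, an integration by parts on the left shows that
\begin{equation}\label{P}
P(g):=\frac1{2\omega}\iint\frac{|y-y'|^2}{|x-x'|^n}\,g(x)g(x')\,dx\,dx'=\int_{\R^n}|\nabla_zW_g|^2.
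\end{equation}

Now let $p(y):=y\min\{1,w/|y|\}$ and $X:=(\psi^2p,0)$. Then $|X|\lesssim w$, $|DX|\lesssim1$ and $\dv X\le2\psi^2+Cw$. In (\ref{stress}) we may replace $v$ by $W+h_1$ at the cost of an error $O(L^{1/4}A)$. As $-\Delta(W+h_1)=u$ in $B_2$, this and (\ref{W}) yield
\begin{equation}\label{up}
-\int\rho X\cdot\nabla W\le2U_1(0)+R_1,\qquad0\le R_1\preceq\Xi^{-1}.
\end{equation}
To estimate the same integral from below, we use (\ref{sym}). With primes indicating evaluation at $x'$,
\[
\psi^2p-\psi'^2p'=\psi\psi'(p-p')+(\psi-\psi')(\psi p+\psi'p').
\]
We have $(p-p')\cdot(y-y')\ge0$ everywhere, and this expression equals $|y-y'|^2$ if both points lie in $\CC\cap B_1$. So the first summand contributes at least $P(g)$, where $g:=\psi u1_\CC$. By the Cauchy-Schwarz inequality, (\ref{P}) and (\ref{W}), the contribution of the second summand is bounded in modulus by
\[
Cw\iint\frac{|y-y'|}{|x-x'|^{n-1}}\,\rho\rho'\lesssim w\Big(\int|\nabla W|^2\Big)^{\frac12}P(\rho)^{\frac12}\preceq\Xi^{-1}.
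\]
Together with (\ref{up}), this gives
\begin{equation}\label{Pup}
P(g)\le2U_1(0)+R_2,\qquad0\le R_2\preceq\Xi^{-1}.
\end{equation}

{\em Step 3: A lower bound for $P(g)$.} By Plancherel's theorem, $P(g)=(2\pi)^{-n}\int|\xi_z|^2|\xi|^{-4}|\hat g|^2d\xi$. Let $\psi_0(z):=\psi(0,z)$, so that $\int\psi_0^2=1$, and define
\[
\Psi(x):=(2\pi)^{-n}\int\frac{|\xi_z|^2}{|\xi|^4}\,\hat\psi_0(\xi_z)e^{ix\cdot\xi}d\xi.
\]
For $\xi_z\ne0$ we have
\[
\int_{\R^2}\frac{|\xi_z|^2}{|\xi|^4}\,d\xi_y=\pi,\qquad\int_{\R^2}\frac{|\xi_z|^2|\xi_y|}{|\xi|^4}\,d\xi_y\lesssim|\xi_z|.
\]
It follows that $\Psi=\frac1{4\pi}\psi+O(|y|)$, and that
\[
(2\pi)^{-n}\int\frac{|\xi_z|^2}{|\xi|^4}\,|\hat\psi_0(\xi_z)|^2d\xi=\frac1{4\pi}.
\]
The Cauchy-Schwarz inequality and the hypothesis on $u(B_1\setminus\CC)$ therefore imply
\[
P(g)\ge4\pi\Big(\int g\Psi\Big)^2\ge\frac1{4\pi}\Big(U_1(0)-C\Lambda^{-\frac18}-Cw\Lambda^{\frac12}\Big)_+^2.
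\]
Since $\Xi=\Lambda^K$, we can fix $K$ so large that $R_2+w\Lambda^{1/2}\lesssim\Lambda^{-1/8}$. Comparison with (\ref{Pup}) then proves the claim.
\end{proof}

It remains to sum over points and scales.

\begin{proof}[Proof of Lemma \ref{L41}]
For $L\in\mathcal I$ let
\[
G_L:=\{x\in G\mid T_L(x)\ge A\Lambda^{-\frac18}\},\qquad E_L:=\{x\in G_L\mid U_{L/\Xi}(x)>8\pi+C_1\Lambda^{-\frac18}\}.
\]
Choose a maximal $L$-separated set $\{x_i\}\subset G_L\setminus\NL$. The balls $B_L(x_i)$ cover $G_L\setminus\NL$, and the doubled balls have bounded overlap. Since $\nu(B_L(x_i))\gtrsim A\Lambda^{-1/8}L^k$, we have $\sum_iL^k\lesssim\Lambda^{1/8}$.

If more than half of $\nu(B_L(x_i))$ is carried by $\NL$, then
\[
u(B_L(x_i))\lesssim\Lambda^{\frac12}L^k\lesssim\Lambda^{\frac58}A^{-1}\nu(B_L(x_i)\cap\NL).
\]
Otherwise Lemmas \ref{L42} and \ref{L43} apply. Using (\ref{fub}) with $\beta=u|_{B_{2L}(x_i)\setminus\CC}$ and $r=s$, we then get
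\[
u(E_L\cap B_L(x_i))\lesssim\Lambda^{\frac58}u(B_{2L}(x_i)\setminus\CC).
\]
Summation and (\ref{core}) give $u(E_L)\lesssim\Lambda^{5/8}\big(u(\NL)+\nu(\NL)/A\big)+\Lambda^{-1/4}$. Hence, by (\ref{rare}),
\begin{equation}\label{EL}
\int_{\mathcal I}u(E_L)\frac{dL}L\lesssim A\Lambda^{-\frac14}.
\end{equation}

Now let $x\in G$. By Lemma \ref{L33} we may assume that $N(x)\le C_0A$. We may also assume that $\lambda(x)<L_0$, since otherwise (\ref{rep}) with $r=L_0$ gives $v(x)\lesssim A^{1/2}(\ln A)^{3/2}$. Let $\bar r$ be the largest $r\in[\lambda,L_0]$ with $T_r(x)\le A\Lambda^{-1/8}$, and let $\bar r:=\lambda$ if there is no such $r$. From (\ref{mono}) and $Z-2b\ge2b-4$ we obtain
\[
\int_\lambda^{\bar r}(b_\rho-2)\frac{d\rho}\rho\lesssim A\Lambda^{-\frac18}.
\]
For $\bar r\le\rho\le L_0/\Xi$ we have $x\in G_{\Xi\rho}$. Thus $b_\rho\le4+C\Lambda^{-1/8}$ unless $x\in E_{\Xi\rho}$. By (\ref{morrey}), the remaining scales up to $L_0$ contribute $O(A^{1/2}\ln A)$ to $\int b_\rho\,d\rho/\rho$. Therefore (\ref{rep}) with $r=L_0$ yields
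\[
v(x)-4N(x)\le CA\Lambda^{-\frac18}+\int_{\mathcal I}1_{E_L}(x)\,|b_{L/\Xi}(x)|\frac{dL}L.
\]
We integrate the positive part against $u$ and apply the Cauchy-Schwarz inequality, (\ref{EL}) and (\ref{Zint}). The result is $O(A\Lambda^{-1/8})$, so that we may take $\gamma:=\frac1{32nK}$.
\end{proof}

\section{Energy, dissipation and concentration}\label{s5}
According to Lemmas \ref{L32} and \ref{L41}, condition (\ref{A}) implies
\begin{equation}\label{key}
\io u\,(v-4N)_+\lesssim A^{1-\gamma}+\eps^{1+\frac1{2n}}A.
\end{equation}
Our first consequence is the inequality announced in the introduction.

\begin{theo}\label{T51}
There is $\theta=\theta(n)\in(0,1)$ such that $\F\ge-C(1+\D+\E)^\theta$ on $\set$.
\end{theo}
\begin{proof}
Since $\F\ge-\io uv-|\Omega|/e$, (\ref{F}) allows us to assume that $Q$ is large. We may also assume that $\io u\ln u\le\io uv\lesssim Q$, for otherwise $\F\ge0$. By (\ref{q}), condition (\ref{A}) holds with $A=Q^{1+\gamma/2}$ and $\eps=CQ^{-\gamma/2}$. With $\theta:=1-\frac\gamma{4n}$, (\ref{key}) and (\ref{ent}) give
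\[
\frac12\io uv\le2\io uN+CQ^\theta\le\io u\ln u+CQ^\theta.
\]
As $\theta\ge\frac{n+1}{n+2}$, the claim follows from (\ref{F}).
\end{proof}

We next describe the pairs for which $\E$ dominates $\D$.

\begin{lem}\label{L52}
Let $(u_j,v_j)\in\set$ satisfy $\sup_j\F(u_j,v_j)<\infty$, $\E(v_j)\to\infty$ and $\D(u_j,v_j)/\E(v_j)\to0$. Then a subsequence satisfies (\ref{agg}) with a stationary varifold $(\Gamma,\vartheta)$. Moreover, there is $\delta>0$ such that
\begin{equation}\label{deep}
\int_{\{u_je^{-v_j}\le e^{-\delta\E(v_j)}\}}u_j\ge\delta\qquad\mbox{for all large }j.
\end{equation}
\end{lem}
\begin{proof}
We omit the index $j$ and take $A:=\E$. By (\ref{q}), condition (\ref{A}) holds with $\eps=o(1)$. Pass to a subsequence along which $u\,dx\rightharpoonup\mu$ and $A^{-1}|\nabla v|^2dx\rightharpoonup\nu_\infty$ on $\bar\Omega$. We may also assume that the extended measures $A^{-1}|\nabla v|^2dx$ converge to some $\tilde\nu$ in $\Omega'$.

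{\em Step 1: Equipartition.} By (\ref{F}) and the upper bound on $\F$, we have $\io u\ln u\lesssim A$. Hence (\ref{ent}) gives $\io uN\lesssim A$ and $\io u(4N-v)\le2\F+o(A)\le o(A)$. Together with (\ref{key}), this shows that
\begin{equation}\label{equi}
\io u\,|v-4N|=o(A).
\end{equation}
Furthermore, testing $-\Delta v=u-f$ by $\varphi v$ with $\varphi\in C^1(\bar\Omega)$ yields $A^{-1}uv\,dx\rightharpoonup\nu_\infty$.

{\em Step 2: Densities.} Put $\tau_r:=\chi_r*\tilde\nu$. For fixed $s$ and large $j$, every point of $\bar\Omega$ is $s$-admissible. Thus (\ref{mono}) gives $\tau_s\le\tau_r+Cr^{1/5}$ in $\bar\Omega$ for $s\le r\le r_1$. Therefore $\tau_r$ converges boundedly to some $\tau_0$ as $r\to0$.

By the remark after Lemma \ref{L31}, the corresponding limits also exist for kernels which approximate a multiple of $1_{B_1}$. Squeezing, we see that $\tilde\nu(B_r(x))/(\alpha_kr^k)$ converges, and its limit must be $\tau_0(x)$. The measure $\tilde\nu$ is the sum of $\nu_\infty$ and its mirror image, the latter taken with a weight $1+O(\dist(\cdot,\Omega))$. Consequently,
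\[
\vartheta(x):=\lim_{r\to0}\frac{\nu_\infty(B_r(x))}{\alpha_kr^k}
\]
exists, with $\tau_0=\vartheta$ in $\Omega$ and $\tau_0=2\vartheta$ on $\pO$.

{\em Step 3: The mass bound.} Insert $Z-2b\ge b^2-2b\ge6b-16$ into (\ref{mono}) and use (\ref{rep}). For fixed $r\le r_1$ we obtain, on $G$,
\begin{equation}\label{8pi}
8\pi v\le T_r+Cr^{\frac15}A+16\pi(4N-v)+C(r)(A+N)^{\frac12}.
\end{equation}
Multiply by $A^{-1}u\varphi$, where $\varphi\ge0$ is continuous, and integrate over $G$. Note that $T_r/A\to\tau_r$ uniformly in $\bar\Omega$. Step 1 and Lemma \ref{L32} then give $8\pi\nu_\infty\le(\tau_r+Cr^{1/5})\mu$, whence
\[
8\pi\nu_\infty\le\tau_0\,\mu.
\]
In particular $0<\vartheta<\infty$ holds $\nu_\infty$-almost everywhere. By Preiss' theorem (\cite{Pr}), a Radon measure whose $k$-dimensional density exists and is positive and finite almost everywhere is $k$-rectifiable. Thus $\nu_\infty=\vartheta\Hk|_\Gamma$ with the rectifiable set $\Gamma:=\{\vartheta>0\}$. Division by $\tau_0$ on $\Gamma$ proves (\ref{agg}).

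{\em Step 4: Stationarity.} Along a further subsequence, $2A^{-1}S\,dx\rightharpoonup\mathsf P\nu_\infty$, where $\mathsf P$ is symmetric, $\mathsf P\le I$ and $\operatorname{tr}\mathsf P=k$. By (\ref{tan}), $\int\mathsf P:DX\,d\nu_\infty=0$ for all fields $X$ tangent to $\pO$.

Let $x$ be a Lebesgue point of $\mathsf P$ at which $\nu_\infty$ has an approximate tangent plane $\Pi$. Take $X=\varphi((\cdot-x)/r)\,gY$, where $\varphi$ is a cut-off function, $g(x)=0$ and $e:=\nabla g(x)\perp\Pi$. Dividing by $r^k$ and letting $r\to0$, we find that $Y(x)\cdot\mathsf P(x)e=0$.

At interior points, $Y$ and $e\perp\Pi$ are arbitrary. At boundary points, $\Pi$ is tangent to $\pO$. There we may take any $e\perp\Pi$ with $Y$ tangent to $\pO$, and also $g=\dist(\cdot,\pO)$ with arbitrary $Y$. Since $\mathsf P$ is symmetric, in both cases $\mathsf P(x)$ vanishes on $\Pi^\perp$. As $\mathsf P\le I$ and $\operatorname{tr}\mathsf P=k$, it is the orthogonal projection onto $\Pi$. Hence $(\Gamma,\vartheta)$ is stationary.

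{\em Step 5: Proof of (\ref{deep}).} By (\ref{8pi}) with $r=r_1$, (\ref{equi}) and Lemma \ref{L32}, we have $\io u(v/A-C)_+\to0$ for some $C$. On the other hand, $\io uv/A\to1$. So there is $\delta>0$ such that $u(\{v\ge3\delta A\})\ge2\delta$ for large $j$. By (\ref{equi}), $N\le v/3$ on this set, except for a part of mass $o(1)$. Wherever both inequalities hold, $ue^{-v}\le e^{2N-v}\le e^{-\delta A}$.
\end{proof}

\section{Large time behavior. Proofs of Theorems \ref{T1} and \ref{T2}}\label{s6}
By Lemma \ref{L21}, a solution belongs at all positive times to $\set$, provided that $M\ge\max\{m,\io v_0\}$. We now combine this with (\ref{energy}).

\begin{proof}[Proof of Theorem \ref{T1}]
The function $y(t):=1+\F(u_0,v_0)-\F(u(\cdot,t),v(\cdot,t))$ satisfies $y\ge1$ and $y'=\D$. For $\delta\in(0,1)$ let $I_\delta$ be the set of times at which $\D\ge\delta(1+\E)$. On $I_\delta$, Theorem \ref{T51} gives $y\le C_\delta(y')^\theta$. Thus the positive nonincreasing function $y^{1-1/\theta}$ has derivative at most $-c_\delta<0$ on $I_\delta$, and so $|I_\delta|<\infty$.

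Choose $s_i$ such that $|I_{1/i}\cap(s_i,\infty)|\le2^{-i}$ for $i\ge2$, and let $\mathcal T$ be the union of these sets. Then $\D/(1+\E)\to0$ as $t\to\infty$ outside $\mathcal T$. If $\F$ is bounded, then $\int_0^\infty\D<\infty$. In that case we enlarge $\mathcal T$ in the same way to ensure that $\D\to0$ outside $\mathcal T$.

Let $t_j\to\infty$ outside $\mathcal T$, and put $z_j:=(u_je^{-v_j})^{1/2}$. Then $\io z_j^2\le m$ and $4\io e^{v_j}|\nabla z_j|^2\le\D(u_j,v_j)$. So whenever $\D(u_j,v_j)\to0$, a subsequence of $(z_j)$ converges in $W^{1,2}(\Omega)$ to a constant $c\ge0$.

Suppose first that $\E(v_j)$ is bounded along a subsequence. Then $\D(u_j,v_j)\to0$, and $\io u_j\ln u_j$ is bounded by (\ref{F}). We may assume that $v_j\to v_\infty$ weakly in $W^{1,2}(\Omega)$ and almost everywhere, and that $u_j=z_j^2e^{v_j}\to c^2e^{v_\infty}$ almost everywhere. By uniform integrability, the latter convergence holds in $L^1(\Omega)$. Since $\Delta v_j-v_j+u_j\to0$ in $L^2(\Omega)$, we obtain (i).

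Otherwise $\E(v_j)\to\infty$, and Lemma \ref{L52} yields (\ref{agg}). Assume in addition that $\F$ is bounded, so that $\D(u_j,v_j)\to0$. Suppose that $c>0$. Then $\varphi_j:=(1-z_j/c)_+$ is bounded by $1$ and tends to $0$ in measure. Testing $-\Delta v_j=u_j-f_j$ by $\varphi_j^2(1+e^{-v_j})$ and using Young's inequality, we get
\[
\io u_j\varphi_j^2\le4\io e^{v_j}|\nabla\varphi_j|^2+2\io|f_j|\varphi_j^2.
\]
Here $f_j-v_j\to0$ in $L^2(\Omega)$. Moreover $v_j$ is bounded in some $L^p(\Omega)$ with $p>1$, because $-\Delta v_j+v_j$ is bounded in $L^1(\Omega)$. Hence $\io u_j\varphi_j^2\to0$, in contradiction to (\ref{deep}). Thus $c=0$. As $v_j$ is bounded in $L^1(\Omega)$, it follows that $u_j=z_j^2e^{v_j}\to0$ in measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $\mu(\bar\Omega)=m<m_\star(\Omega)$ is incompatible with (\ref{agg}), Lemma \ref{L52} shows by contradiction that for each $F_0\in\R$,
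\begin{equation}\label{coer}
\E\le C(F_0)(1+\D)\qquad\mbox{on }\set\cap\{\F\le F_0\}.
\end{equation}
Taking $F_0=0$ and using Theorem \ref{T51}, we find $c_1>0$ such that $-\F\le c_1(\D^\theta+1)$ on $\set$. If $y:=-\F$ satisfies $y\ge2c_1$ at some time, then from that time on $y'\ge(y/2c_1)^{1/\theta}$. The solution can then exist for at most a further time $2c_1\theta/(1-\theta)$. This proves (b), and it also proves the boundedness of $\F$ in (a).

For a global solution, therefore, $\int_0^\infty\D<\infty$, and only alternative (i) can occur. Given any $t_j\to\infty$, choose $t_j'\in[t_j,t_j+1]\setminus\mathcal T$ for large $j$. For $\varphi\in C^1(\bar\Omega)$, the first equation in (\ref{0}) gives
\[
\Big|\io\varphi\,\big(u(\cdot,t_j')-u(\cdot,t_j)\big)\Big|\le\|\nabla\varphi\|_\infty\Big(m\int_{t_j}^{t_j+1}\D\Big)^{\frac12}\to0.
\]
Applying Theorem \ref{T1} to $(t_j')$ completes the proof of (a).
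\end{proof}

\section{The critical mass of a ball. Proof of Theorem \ref{T3}}\label{s7}
The value of $m_\star(B_R)$ results from the following density bound.

\begin{lem}\label{L71}
Let $(\Gamma,\vartheta)$ be a stationary varifold in $\bar B_1$, and let $V:=\int_\Gamma\vartheta\,d\Hk$. Then $V\ge c(p)\alpha_k\vartheta(p)$ for $\Hk$-almost every $p\in\Gamma$, where $c(p):=1$ in $B_1$ and $c(p):=2$ on $\partial B_1$.
\end{lem}
\begin{proof}
Let $p\ne0$ be a point at which the varifold has a tangent plane of multiplicity $\vartheta(p)$. Let $\zeta_\eps(x):=\zeta(|x-p|/\eps)$, where $\zeta$ is smooth and nondecreasing, vanishes near $0$ and equals $1$ on $[1,\infty)$. The fields $R_a(x):=(x-a)/|x-a|^k$ have nonnegative divergence along every $k$-plane.

{\em The case $k\ge2$.} With $I_t:=(t|p|)^{2-k}R_{p/(t|p|^2)}$, define
\begin{equation}\label{green}
X:=x-R_p-I_1-(k-2)\int_0^1I_t\,\frac{dt}t.
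\end{equation}
On $\partial B_1$ we have $x\cdot I_t=(t^2|p|^2-t\,x\cdot p)|x-tp|^{-k}$. Hence
\[
x\cdot(R_p+I_1)=|x-p|^{2-k},\qquad(k-2)\int_0^1x\cdot I_t\,\frac{dt}t=1-|x-p|^{2-k},
\]
so that $X$ is tangent to $\partial B_1$. Moreover $\dv_\Gamma X\le k$, and $X=-c(p)R_p+o(|x-p|^{1-k})$ near $p$. Testing with $\zeta_\eps X$ and letting $\eps\to0$ gives $kV\ge c(p)k\alpha_k\vartheta(p)$.

{\em The case $k=1$, $|p|<1$.} We first note that $\int_\Gamma\vartheta\dv_\Gamma Y\,d\mathcal H^1\ge0$ whenever $Y\in C^1$ satisfies $Y\cdot x\ge0$ on $\partial B_1$. Indeed, let $h_\delta$ increase from $0$ at $1-\delta$ to $1$ at $1$, with $h_\delta'\le2/\delta$. Then $Y-(Y\cdot x)h_\delta(|x|)x$ is tangent to $\partial B_1$. The divergence along $\Gamma$ of the subtracted field is nonnegative almost everywhere on $\Gamma\cap\partial B_1$. It is bounded from below on $\{1-\delta<|x|<1\}$, uniformly in $\delta$, and it vanishes elsewhere. Letting $\delta\to0$ proves the claim. Now take $Y=\zeta_\eps(x-R_p)$ and let $\eps\to0$. Since $|R_p|=1$, this field is permitted, and we obtain $V\ge2\vartheta(p)$.

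{\em The case $k=1$, $|p|=1$.} Use cylindrical coordinates with radius $r$ and angle $\phi$ about the axis through $0$ that is orthogonal to $p$ and to the tangent of $\Gamma$ at $p$. For periodic $h$, the field $h(\phi)re_\phi$ is tangent to $\partial B_1$. Its divergence along a unit vector $\tau$ is $h'(\phi)(\tau\cdot e_\phi)^2$. Cutting off near the axis causes an error which vanishes in the limit. Hence the image of $(\tau\cdot e_\phi)^2\vartheta\,\mathcal H^1|_{\Gamma\cap\{r>0\}}$ under $\phi$ equals $a\,d\phi$ with a constant $a\le V/2\pi$. Blowing up at $p$ shows that $a\ge\vartheta(p)$. Thus $V\ge2\pi\vartheta(p)\ge4\vartheta(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Integrating the bound of Lemma \ref{L71} over $\Gamma$ gives $\Hk(\Gamma\cap B_1)+\frac12\Hk(\Gamma\cap\partial B_1)\ge\alpha_k$. Equality holds for a flat $k$-dimensional disc through the center. By scaling, $m_\star(B_R)=8\pi\alpha_kR^k$.

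Now let $m\ge m_\star(B_R)$, write $x=(y,z)\in\R^2\times\R^k$, and for small $\lambda>0$ put
\[
\bar u:=\frac{8\lambda^2}{(\lambda^2+|y|^2)^2},\qquad v:=-2\ln(\lambda^2+|y|^2)+\frac{2|x|^2}{R^2}+h+c_0.
\]
Here $h$ solves $-\Delta h+h=0$ with $\partial_\nor h=-\frac4R\frac{\lambda^2}{\lambda^2+|y|^2}$, so that $\partial_\nor v=0$. By comparison, $h$ is bounded uniformly in $\lambda$. We can thus fix $c_0$ such that $v>0$. Elliptic estimates give $\|\nabla h\|_{L^4}\lesssim\|\partial_\nor h\|_{L^4(\partial B_R)}\lesssim\lambda^{1/2}$.

Since $\io\bar u<m_\star(B_R)$, we may let $u:=\bar u+c_\lambda\varphi^2$, where $\varphi\not\equiv0$ is a fixed smooth function supported away from $\{y=0\}$, and the bounded constant $c_\lambda>0$ is determined by $\io u=m$. Then $v$ and $f=\Delta v+u$ are bounded in $L^2(\Omega)$, and
\[
\io\frac{|\nabla u-u\nabla v|^2}u\lesssim1+\|\bar u\|_{L^2}\|\nabla h\|_{L^4}^2\lesssim1.
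\]
So $\D$ is bounded. Finally, $\F=\io u(\ln u-\frac12v)+O(1)$ is bounded as well, because $\ln\bar u-\frac12v=-\ln(1+|y|^2/\lambda^2)+O(1)$. On the other hand, $\E(v)\to\infty$ as $\lambda\to0$.
\end{proof}

\end{document}
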